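\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\XX}{\mathsf X}
\newcommand{\dist}{\mathsf d}
\newcommand{\mass}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathrm D}
\newcommand{\hh}{\mathrm h}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lp}{\mathrm L}
\newcommand{\HS}{\mathrm H^{1,2}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\TestV}{\mathrm{TestV}}
\newcommand{\EE}{\mathcal E}
\newcommand{\Sm}{\mathcal S}
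\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\newcommand{\fr}{\hfill$\blacksquare$}

\begin{document}
\title[BV differentials on $\RCD(K,\infty)$ spaces]{The differential of BV functions\\ on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brena and Gigli showed that the differential of a vector valued BV function on an $\RCD(K,\infty)$ space is a local vector measure of the form $\nu|\DD F|$. What does this measure look like? How does it behave under composition? The known answers require an upper bound on the dimension.

We remove this bound. Outside a set of zero $1$-capacity, a BV function has at most two traces at each point, and the heat kernel gives them equal weight. From this we obtain the representation of the jump part, the Leibniz rule and the Ambrosio--Dal Maso chain rule for all Lipschitz functions. We also prove Alberti's rank-one theorem in the same generality.
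\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the structure of the differential of BV functions on spaces with Ricci curvature bounded from below. We start from the theory of local vector measures of Brena and Gigli \cite{BG}. Its main outcome in the $\RCD$ setting is \cite[Theorem 2.17]{BG} (numbers refer to the first arXiv version): if $(\XX,\dist,\mass)$ is $\RCD(K,\infty)$ and $F\in\BV(\XX)^n$, then the differential of $F$ is a representable vector measure,
\[
\DD F=\nu_F|\DD F|,\qquad |\nu_F|=1\quad|\DD F|\text{-a.e.}
\]
Much more is known on $\RCD(K,N)$ spaces with $N<\infty$:
\begin{itemize}
\item[A)] $F$ has two one-sided traces, and the Leibniz and Vol'pert rules hold (\cite{BGa}, and \cite[2.19--2.21]{BG}).
\item[B)] The general chain rule of \cite{ADM} holds (\cite{BGb}).
\item[C)] The rank-one theorem of \cite{Alb} holds (\cite{ABP}).
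\end{itemize}
These results rest on the blow-up analysis of sets of finite perimeter in \cite{ABS,BPS} and on the codimension one Hausdorff measure. The introduction of \cite{BGa} singles out these tools as the reason for assuming $N<\infty$. For $N=\infty$ the space need be neither doubling nor locally compact, and to our knowledge none of A), B), C) was known in this generality.

We prove all three for $N=\infty$. Averages on balls are replaced by the heat kernel $\hh_t\delta_x$. The Hausdorff measure is replaced by $\Sm$, the smallest Borel measure that dominates the perimeter measure of every set $E$ with $\chi_E\in\BV(\XX)$. Exceptional sets are measured by the BV capacity $\capa_1$. Its null sets are negligible for $\Sm$ and for the total variation of every BV function (Lemma \ref{lem:cap}); in $\RR^d$ they are the $\mathcal H^{d-1}$-null sets.

\begin{thma}\label{main}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space and $F\in\BV(\XX)^n$.
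\begin{enumerate}[label=\roman*)]
\item \emph{Traces.} There are a Borel set $N$ with $\capa_1(N)=0$ and Borel maps $F^l,F^r:\XX\setminus N\to\RR^n$ such that, for every $x\notin N$,
\[
F_*(\hh_t\delta_x)\rightharpoonup\tfrac12\big(\delta_{F^l(x)}+\delta_{F^r(x)}\big)\qquad\text{as }t\searrow0 .
\]
We put $\bar F:=\frac12(F^l+F^r)$ and $J_F:=\{F^l\ne F^r\}$.
\item \emph{Jump part.} The measure $\Sm\mres J_F$ is $\sigma$-finite. There is a vector field $\nu^J$, of norm $1$ $\Sm$-a.e.\ on $J_F$, such that for every Lipschitz $\varphi:\RR^n\to\RR$ with $\varphi(0)=0$
\[
\DD(\varphi\circ F)\mres J_F=\big(\varphi(F^r)-\varphi(F^l)\big)\,\nu^J\,\Sm\mres J_F .
\]
\item \emph{Diffuse part.} Let $V(x)\subseteq\RR^n$ be the range of the matrix $(\nu_{F,i}\cdot\nu_{F,j})(x)$, and let $\varphi$ be as above. For $|\DD F|$-a.e.\ $x\notin J_F$, the restriction of $\varphi$ to $\bar F(x)+V(x)$ is differentiable at $\bar F(x)$. Calling $\nabla_V\varphi(\bar F)\in V$ its gradient,
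\[
\DD(\varphi\circ F)\mres(\XX\setminus J_F)=\nabla_V\varphi(\bar F)\,\DD F\mres(\XX\setminus J_F).
\]
\item \emph{Rank one.} We have $\dim V=1$ a.e.\ with respect to the part of $|\DD F|$ that is singular to $\mass$. In other words, there $\nu_F=\xi\otimes\nu$ with $\xi(x)\in\RR^n$ and $\nu$ a single vector field.
\end{enumerate}
\end{thma}

In particular, the two calculus rules of \cite{BG} hold on every $\RCD(K,\infty)$ space:
\begin{align}
\DD(fg)&=\bar f\,\DD g+\bar g\,\DD f&&\text{for }f,g\in\BV(\XX)\cap\Lp^\infty(\mass),\tag{L}\label{L}\\
\DD(\varphi\circ F)&=\Big(\int_0^1\nabla\varphi\big(rF^r+(1-r)F^l\big)\dd r\Big)\DD F&&\text{for $\varphi$ Lipschitz and $C^1$, }\varphi(0)=0.\tag{V}\label{V}
\end{align}
Without the curvature assumption, \eqref{L} can fail for every choice of representatives (Example \ref{ex}). We make no claim on rectifiability of $J_F$ or on densities with respect to balls.

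\subsection*{Sets}
The core of the paper is Theorem \ref{thm:sets}: if $\chi_E\in\BV(\XX)$, then $\hh_t\chi_E(x)$ converges to $0$, $\frac12$ or $1$ for all $x$ outside a $\capa_1$-null set. The closest earlier result in infinite dimensions is due to Ambrosio and Figalli \cite{AF}. In Wiener spaces they proved that the Ornstein--Uhlenbeck semigroup of $\chi_E$ converges to $\frac12$ in $\Lp^2$ of the perimeter measure; see \cite{AMP} for the resulting calculus.

Our argument is different. If $E$ is a half-space, then $\hh_t\chi_E$ satisfies two differential identities, one of which is equality in the Gaussian gradient bound of Bakry and Ledoux \cite{BL}. For a general $E$ we show that the errors in both are square summable over all scales, with a bound given by the perimeter. At a point where this sum is finite, the law of $\hh_t\chi_E$ under $\hh_t\delta_x$ almost solves a one dimensional Ornstein--Uhlenbeck equation in the variable $\log t$. This leaves only three possible limits.

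\subsection*{Functions}
The Leibniz rule follows from Theorem \ref{thm:sets} and the symmetry of the heat flow. Symmetry is used in this way in \cite{AF}, and Leibniz formulas involving weak limit points of $\hh_tf$ appear in \cite{BCM}. The jump formula then follows by algebra. We pass from \eqref{L} to \eqref{V} through polynomials, as in \cite{BGa}. We pass from \eqref{V} to Lipschitz functions through the decomposability bundle of \cite{AM}, as in \cite{BGb}, but without the charts used there.

For the rank-one property we combine Bochner's inequality with a refined Kato inequality and obtain a quantity that is almost monotone along the heat flow. In $\RR^d$, a heat flow proof of Alberti's theorem, and of the De Philippis--Rindler theorem for first order operators, was recently given by Gennaioli and Rindler \cite{GR}; see also \cite{DGPR}. Our argument has in common with theirs the use of heat flow dissipation away from the wave cone. What is needed here is an intrinsic estimate that does not depend on the dimension.

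\section{Background}

\subsection{Notation and known results}
Throughout, $(\XX,\dist,\mass)$ is an $\RCD(K,\infty)$ space with full support. After rescaling the distance we may assume $K=-1$, and we set
\[
\tau=\tau(t):=1-e^{-2t}.
\]
The letter $C$ denotes absolute constants. Integrals with no indicated measure are taken on $\XX$ with respect to $\mass$.

Let $\Phi$ be the standard Gaussian distribution function and $I:=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$. On $(0,1)$ we have $I'=-\Phi^{-1}$ and $II''=-1$. Moreover $|\Phi^{-1}|^kI$ is bounded for every $k\geq0$.

\smallskip
\emph{The heat kernel} (\cite{AGS,AGMR}). For $x\in\XX$ and $t>0$, $\hh_t\delta_x=p_t(x,\cdot)\mass$ is a probability measure. We always use the version $\hh_tg(x):=\int g\dd\hh_t\delta_x$. It is Lipschitz if $g$ is bounded, and it converges pointwise to $g$ if $g\in C_b(\XX)$. For a finite measure $\mu$ we put $\hh_t\mu:=\int\hh_t\delta_x\dd\mu(x)\ll\mass$.

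The Harnack inequality $(\hh_tg(x))^2\le e^{c_t\dist(x,y)^2}\hh_t(g^2)(y)$ of \cite{Li}, integrated over $y\in B_1(x)$, gives $p_t(x,\cdot)\in\Lp^2(\mass)$. By the semigroup property, $t\mapsto p_t(x,\cdot)$ is then $C^1$ in $\Lp^2(\mass)$, with derivative $\Delta p_t(x,\cdot)$.

\smallskip
\emph{Gradient estimates.} We use
\begin{align}
|\nabla\hh_tg|&\le e^t\hh_t|\nabla g|&&\text{for }g\in\HS(\XX),\label{BE}\\
\tau|\nabla\hh_tg|^2&\le I(\hh_tg)^2&&\text{for }g\in\Lp^2(\mass),\ 0\le g\le1,\label{BL}\\
\hh_t(g^2)-(\hh_tg)^2&\le(e^{2t}-1)\big\||\nabla g|\big\|_\infty^2&&\text{for bounded }g\in\HS(\XX)+\RR.\label{var}
\end{align}
The first is \cite[Corollary 3.5]{Sav} and the second follows from \cite[Proposition 3.1]{DPM}. The third follows from \eqref{BE} by differentiating $s\mapsto\hh_s((\hh_{t-s}g)^2)$, and by continuity it holds at every point.

Let $g,g'\in D(\Delta)$ be bounded and Lipschitz, with Laplacian in $\HS(\XX)$. By \cite{Sav} and \cite[Section 3.3]{Gig}, they have symmetric Hessians with Hilbert--Schmidt norm in $\Lp^2(\mass)$, and $\nabla g\cdot\nabla g'\in\HS(\XX)$ has gradient $\Hess g\,\nabla g'+\Hess g'\,\nabla g$. Moreover Bochner's inequality
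\begin{equation}\label{boch}
\int\phi\,\nabla g\cdot\nabla\Delta g\le-\frac12\int\nabla\phi\cdot\nabla|\nabla g|^2-\int\phi\,\big(|\Hess g|^2-|\nabla g|^2\big)
\end{equation}
holds for every bounded nonnegative $\phi\in\HS(\XX)+\RR$. Constants are included by a cut-off, since $|\nabla|\nabla g|^2|\in\Lp^1(\mass)$.

\smallskip
\emph{BV functions.} We follow \cite{BG} and put $\|f\|_\BV:=\|f\|_{\Lp^1}+|\DD f|(\XX)$. Let $\EE$ be the family of Borel sets $E$ with $\chi_E\in\BV(\XX)$, and $\per(E,\cdot):=|\DD\chi_E|$. We define
\begin{align*}
\capa_1(B)&:=\inf\{\|\phi\|_\BV:\ \phi\ge1\ \mass\text{-a.e.\ on an open set containing }B\},\\
\Sm(B)&:=\sup\Big\{\sum_j\per(E_j,B_j):\ E_j\in\EE,\ \{B_j\}_j\text{ a countable Borel partition of }B\Big\}.
\end{align*}
Then $\capa_1$ is countably subadditive and $\Sm$ is a Borel measure.

We freely use the coarea formula and three standard facts. The truncations of $f\in\BV(\XX)$ converge to $f$ in $\|\cdot\|_\BV$. We have $|\DD g|\le|\nabla g|\mass$ for $g\in\HS(\XX)\cap\Lp^1(\mass)$. We have $|\DD(\varphi\circ F)|\le\mathrm{Lip}(\varphi)|\DD F|$.

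Let $\capa$ be the $2$-capacity. Sobolev functions and test vector fields are identified with their quasi-continuous representatives, and convergence in $\HS(\XX)$ implies $\capa$-a.e.\ convergence along a subsequence (\cite{DGP}). The space $\TestV(\XX)$ is the one in \cite[Section 2.1]{BG}. It is stable under multiplication by bounded functions in $\HS(\XX)$, and $\TestV(\XX)^n$ is stable under $v\mapsto v/(1\vee|v|)$. If $\mu\ll\capa$ is finite, then $\TestV(\XX)$ is dense in the Hilbert module $\Lp^2_\mu(T\XX)$, by \cite[Lemma 2.5]{BG}.

By \cite[Theorem 2.17]{BG}, for $F\in\BV(\XX)^n$ we have $|\DD F|\ll\capa$, and $\DD F=\nu_F|\DD F|$ is the only representable measure with
\begin{equation}\label{ibp}
\int v\cdot\dd\DD F:=\int v\cdot\nu_F\dd|\DD F|=-\sum_i\int F_i\dive v_i\qquad\text{for }v\in\TestV(\XX)^n.
\end{equation}
In particular $F\mapsto\DD F$ is linear and $|\DD F_i|=|\nu_{F,i}||\DD F|$.

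Let $\mathcal V\subseteq\TestV(\XX)$ be the span of the fields $\eta\nabla g$, where $\eta$ is Lipschitz with bounded support and $g$ is a test function with bounded Laplacian. It is still dense in $\Lp^2_\mu(T\XX)$. For $v\in\mathcal V$ we have $\dive v\in\Lp^1\cap\Lp^\infty(\mass)$ and $\int\dive v=0$. We use \eqref{ibp} only when $F$ is bounded or $v\in\mathcal V^n$, so its right hand side is an ordinary integral.

\subsection{Two lemmas}
For two vectors put $|a_1\wedge a_2|^2:=|a_1|^2|a_2|^2-(a_1\cdot a_2)^2$. For $A=(a_1,a_2)$ put
\[
u(A):=\frac{|a_1\wedge a_2|^2}{|A|^3},\qquad u(0):=0.
\]
This function is Lipschitz and positively $1$-homogeneous. The first lemma is a version of Reshetnyak's continuity theorem.

\begin{lem}\label{lem:resh}
Let $F\in(\BV(\XX)\cap\Lp^\infty(\mass))^n$, $\mu:=|\DD F|$ and $A_t:=(\nabla\hh_tF_i)_i$. Then
\begin{equation}\label{BEBV}
|A_t|\mass\le e^t\hh_t\mu,\qquad\lim_{t\searrow0}\int|A_t|=\mu(\XX).
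\end{equation}
Moreover, let $\Lambda(A):=v\cdot A$ for some $v\in\TestV(\XX)^n$, or let $n=2$ and $\Lambda:=u$. Then
\begin{equation}\label{resh}
\Lambda(A_t)\mass-\hh_t\big(\Lambda(\nu_F)\mu\big)\to0\qquad\text{in total variation as }t\searrow0.
\end{equation}
\end{lem}
\begin{proof}
\textsc{Step 1}. Take equibounded Lipschitz functions $f_k$ with bounded support such that $f_k\to F_i$ in $\Lp^1(\mass)$ and $\mathrm{lip}(f_k)\mass\rightharpoonup|\DD F_i|$ in duality with $C_b(\XX)$ (see \cite{BGa}). Testing \eqref{BE} with nonnegative $\phi\in C_b(\XX)$ and passing to the limit, we get $|\nabla\hh_tF_i|\mass\le e^t\hh_t(|\nu_{F,i}|\mu)$. Minkowski's inequality then gives the first part of \eqref{BEBV}.

Given $\varepsilon>0$, choose $w\in\TestV(\XX)^n$ with $|w|\le1$ and $\int|w-\nu_F|\dd\mu\le\varepsilon$. By \eqref{ibp},
\[
\int A_t\cdot w=-\sum_i\int\hh_tF_i\dive w_i\ \longrightarrow\ \int w\cdot\nu_F\dd\mu\ge\mu(\XX)-\varepsilon .
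\]
This gives the second part of \eqref{BEBV}.

\textsc{Step 2}. Write $\hh_t\mu=\rho_t\mass$. Since $e^{-t}|A_t|\le\rho_t$, the Cauchy--Schwarz inequality gives
\[
\Big(\int|e^{-t}A_t-\rho_tw|\Big)^2\le\mu(\XX)\int\big(2\rho_t-2e^{-t}A_t\cdot w\big).
\]
The $\limsup$ of the right hand side is at most $2\varepsilon\mu(\XX)$. Put $\phi:=\Lambda(w)$ and let $L$ be the Lipschitz constant of $\Lambda$ in the variable $A$. By homogeneity,
\[
\limsup_{t\searrow0}\int|\Lambda(A_t)-\phi\rho_t|\le L\sqrt{2\varepsilon\mu(\XX)}.
\]
Also, $\hh_t(\phi\mu)-\hh_t(\Lambda(\nu_F)\mu)$ has total variation at most $L\varepsilon$.

It remains to treat $\phi\,\hh_t\mu-\hh_t(\phi\mu)$. Its total variation is at most $\int|\phi(y)-\phi(x)|\dd\pi_t$, where $\dd\pi_t(x,y):=\dd\hh_t\delta_x(y)\dd\mu(x)$. For bounded $g\in\HS(\XX)$,
\[
\int|g(y)-g(x)|^2\dd\pi_t=\int\big(\hh_t(g^2)-2g\,\hh_tg+g^2\big)\dd\mu\to0,
\]
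because $\hh_tg\to g$ and $\hh_t(g^2)\to g^2$ in $\HS(\XX)$, and $\mu\ll\capa$. Now $\phi$ is a continuous function of finitely many such $g$, namely $v\cdot w$ or the products $w_i\cdot w_j$. Hence $\int|\phi(y)-\phi(x)|\dd\pi_t\to0$. As $\varepsilon$ is arbitrary, \eqref{resh} follows.
\end{proof}

\begin{lem}\label{lem:cap}
If $N$ is Borel and $\capa_1(N)=0$, then $|\DD g|(N)=0$ for every $g\in\BV(\XX)$. Hence $\Sm(N)=0$.
\end{lem}
\begin{proof}
We may assume that $g$ is bounded. Fix $Z\subseteq N$ compact and $v\in\mathcal V$. Let $\eta:\XX\to[0,1]$ be Lipschitz with bounded support and equal to $1$ on $Z$. Let $\phi\in\BV(\XX)$ take values in $[0,1]$ and be equal to $1$ near $Z$. By \eqref{ibp} and \eqref{BEBV},
\[
\Big|\int\hh_t\phi\,\eta v\cdot\dd\DD g\Big|=\Big|\int g\big(\hh_t\phi\dive(\eta v)+\eta v\cdot\nabla\hh_t\phi\big)\Big|\le c\,e^t\|\phi\|_\BV,
\]
where $c$ depends only on $g,v,\eta$. Since $\hh_t\phi\to1$ on $Z$, we get
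\[
\Big|\int_Zv\cdot\dd\DD g\Big|\le c\|\phi\|_\BV+\|v\|\int_{\XX\setminus Z}\eta\dd|\DD g|.
\]
Take the infimum over $\phi$ and then let $\eta\searrow\chi_Z$. The left hand side vanishes for all $v\in\mathcal V$, so $|\DD g|(Z)=0$ by density. We conclude by inner regularity.
\end{proof}

\section{The theory for sets of finite perimeter}

\begin{thm}\label{thm:sets}
Let $E\in\EE$. For every $x$ outside a set of zero $1$-capacity, $\lim_{t\searrow0}\hh_t\chi_E(x)$ exists and belongs to $\{0,\frac12,1\}$. Moreover,
\begin{equation}\label{capest}
\capa_1\big(\{x:\hh_t\chi_E(x)\not\to0\}\big)\le C\|\chi_E\|_\BV .
\end{equation}
\end{thm}

In this section $E$ is fixed and $P:=\per(E,\XX)$. For $t\in(0,1]$ we write
\[
f=f_t:=\hh_t\chi_E,\qquad z:=\Phi^{-1}(f),\qquad I:=I(f),\qquad q:=\frac{\tau|\nabla f|^2}{I^2},\qquad R:=\tau\Delta f+zI.
\]
On $\{f\in\{0,1\}\}$ we have $\nabla f=0$ a.e., and there we set $q$, $|\nabla f|^2/I$ and all products $z^kI$ equal to $0$. By \eqref{BL}, $0\le q\le1$. For a Euclidean half-space, with $2t$ in place of $\tau$, one has $q=1$ and $R=0$.

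\subsection{An estimate over all scales}

\begin{lem}\label{lem:carl}
We have $\displaystyle\int_0^1\tau^{-3/2}\int\big(R^2+I(1-q)\big)\dd\mass\dd t\le CP$.
\end{lem}
\begin{proof}
\textsc{Step 1}. Let $\beta\in C^2([0,1])$ with $\beta(0)=\beta(1)=0$. Then
\begin{equation}\label{beta}
\int\beta(f_t)=-\int_0^t\!\int\beta''(f_r)|\nabla f_r|^2\dd\mass\dd r .
\end{equation}
Indeed, the two sides have the same derivative, since the linear part of $\beta$ is taken care of by conservation of mass. Both tend to $0$ as $t\searrow0$, since $f_t\to\chi_E$ in $\Lp^1(\mass)$.

We extend \eqref{beta} to $\beta=I$ and $\beta=I^2$. Let $\beta_k$ vanish at $0$ and $1$ and satisfy $\beta_k''=(-k)\vee\beta''\wedge k$. For $\beta=I$, the Green function of $[0,1]$ shows that $\beta_k\nearrow I$. Monotone convergence, \eqref{BL} and \eqref{BEBV} give
\begin{equation}\label{J}
J(t):=\int I(f_t)=\int_0^t\!\int\frac{|\nabla f_r|^2}{I(f_r)}\dd\mass\dd r\le\int_0^t\tau(r)^{-1/2}e^rP\dd r\le C\tau(t)^{1/2}P.
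\end{equation}
For $\beta=I^2$ we have $|\beta''|=2|(\Phi^{-1})^2-1|\le C/I$, so $|\beta_k|\le CI$ and dominated convergence applies. Therefore, for a.e.\ $t$,
\begin{equation}\label{ders}
J'=\frac1\tau\int Iq,\qquad\frac{\mathrm d}{\mathrm dt}\int I^2=-\frac2\tau\int(z^2-1)I^2q .
\end{equation}

\textsc{Step 2}. Since $\tau'=2(1-\tau)$, we have
\[
(\tau^{-1/2}J)'=-\tau^{-3/2}\int I(1-q)+\tau^{-1/2}J.
\]
By \eqref{J}, $0\le\tau^{-1/2}J\le CP$. Integrating on $(\varepsilon,1)$ and letting $\varepsilon\searrow0$, we obtain
\begin{equation}\label{first}
\int_0^1\tau^{-3/2}\int I(1-q)\dd\mass\dd t\le CP.
\end{equation}

\textsc{Step 3}. The function $\Phi^{-1}I$ is continuous on $[0,1]$, is $O(\sqrt r)$ as $r\searrow0$, and has derivative $1-(\Phi^{-1})^2$. Also $(1-z^2)^2|\nabla f|^2\le CI/\tau\in\Lp^1(\mass)$. Approximating $\Phi^{-1}I$ by Lipschitz functions, we see that $zI\in\HS(\XX)$ with gradient $(1-z^2)\nabla f$. An integration by parts gives
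\[
\int R^2=\tau^2\int(\Delta f)^2+\int I^2\big(2(z^2-1)q+z^2\big).
\]
Put
\[
Y(t):=\frac12\tau^{1/2}\int|\nabla f|^2+\frac32\tau^{-1/2}\int I^2 .
\]
By \eqref{BL} and \eqref{J}, $0\le Y\le CP$. By \eqref{ders} and $\frac{\mathrm d}{\mathrm dt}\int|\nabla f|^2=-2\int(\Delta f)^2$,
\[
\tau^{3/2}Y'=-\tau^2\int(\Delta f)^2+\int I^2\Big((1-\tau)\frac{q-3}2-3(z^2-1)q\Big).
\]
Adding the last two identities,
\[
\int R^2+\tau^{3/2}Y'=\int I^2\Big(\big(z^2-\tfrac32\big)(1-q)+\tau\,\frac{3-q}2\Big)\le C\int I(1-q)+C\tau J .
\]
Divide by $\tau^{3/2}$ and integrate in $t$. The claim follows from \eqref{J}, \eqref{first} and the bounds on $Y$.
\end{proof}

We collect the two errors in the function $\Omega_t:=|R|+I^2(1-q)$, which depends continuously on $t$ in $\Lp^2(\mass)$. We put
\[
Q(x):=\int_0^1\big(\hh_t\Omega_t(x)\big)^2\frac{\mathrm dt}{\tau}.
\]

\begin{cor}\label{cor:Q}
For every $\kappa>0$ we have $\capa_1(\{Q>\kappa\})\le CP/\kappa$.
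\end{cor}
\begin{proof}
Each $\hh_t\Omega_t$ is the increasing limit of the continuous functions $\hh_t(\Omega_t\wedge k)$. By Fatou's lemma $Q$ is lower semicontinuous, so $\{Q>\kappa\}$ is open. Since $\||\nabla\hh_tg|\|_{\Lp^2}\le t^{-1/2}\|g\|_{\Lp^2}$,
\[
\|(\hh_t\Omega_t)^2\|_\BV\le\int(\hh_t\Omega_t)^2+2\int\hh_t\Omega_t\,|\nabla\hh_t\Omega_t|\le C\tau^{-1/2}\int\Omega_t^2 .
\]
We have $\Omega_t^2\le C(R^2+I(1-q))$, and the BV norm is convex and lower semicontinuous on $\Lp^1(\mass)$. Hence Lemma \ref{lem:carl} gives $\|Q\|_\BV\le CP$. Use $Q/\kappa$ in the definition of $\capa_1$.
\end{proof}

\subsection{Convergence at a point}
Fix $x\in\XX$ and use the time variable
\[
s:=-\int_t^1\frac{\mathrm dr}{\tau(r)}\in(-\infty,0],
\]
which tends to $-\infty$ as $t\searrow0$. Let $\lambda_s$ be the law of $z=\Phi^{-1}(f_t)$ under $\hh_t\delta_x$, a probability measure on $[-\infty,\infty]$. Put
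\[
b(s):=\int\Phi\dd\lambda_s=\hh_{2t}\chi_E(x),\qquad\omega(s):=\hh_t\Omega_t(x).
\]
Then $b$ is continuous and $\int_{-\infty}^0\omega^2\dd s=Q(x)$. Let $\mathcal L:=\partial_z^2-z\partial_z$.

\begin{lem}\label{lem:OU}
\begin{enumerate}[label=\roman*)]
\item Let $\zeta\in C^2([s_0,s_1]\times\RR)$ have compact support. Then
\[
\Big|\int\zeta(s_1,\cdot)\dd\lambda_{s_1}-\int\zeta(s_0,\cdot)\dd\lambda_{s_0}-\int_{s_0}^{s_1}\!\!\int(\partial_s+\mathcal L)\zeta\dd\lambda_s\dd s\Big|\le c_\zeta\int_{s_0}^{s_1}\omega\dd s,
\]
where $c_\zeta$ depends only on bounds for the $C^2$ norm of $\zeta$ and for $|z|$ on its support.
\item For every $\delta>0$ there is $M(\delta)<\infty$ such that $b(s)\in[\delta,1-\delta]$ implies $\int z^2\dd\lambda_s\le M(\delta)$.
\end{enumerate}
\end{lem}
\begin{proof}
i) Put $\psi(s,r):=\zeta(s,\Phi^{-1}(r))$, which vanishes for $r$ near $0$ and $1$. Primes denote derivatives in the second variable, so that
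\[
I\psi'=\zeta',\qquad I^2\psi''=\zeta''+z\zeta'.
\]
The curve $g_t:=\psi(s(t),f_t)$ is $C^1$ in $\Lp^2(\mass)$. Moreover $g_t\in D(\Delta)$, with $\Delta g_t=\psi'\Delta f+\psi''|\nabla f|^2$. Since $\int\zeta\dd\lambda_s=\int g_t\,p_t(x,\cdot)$, we get
\[
\frac{\mathrm d}{\mathrm ds}\int\zeta\dd\lambda_s=\tau\,\hh_t(\partial_tg_t+\Delta g_t)(x)=\hh_t\big(\partial_s\psi+2\psi'\tau\Delta f+\psi''I^2q\big)(x).
\]
Substituting $\tau\Delta f=R-zI$, the function in the last parentheses becomes
\[
(\partial_s+\mathcal L)\zeta+2\psi'R-\psi''I^2(1-q).
\]
The sum of the last two terms is bounded in absolute value by $c_\zeta\Omega_t$.

ii) By \eqref{BL}, the truncation $z^L:=(-L)\vee z\wedge L$ satisfies $|\nabla z^L|^2\le1/\tau$. By \eqref{var}, its variance under $\hh_t\delta_x$ is at most $e^{2t}\le e^2$. If its mean exceeds $a>0$, Chebyshev's inequality gives $b(s)\ge\Phi(a/2)(1-4e^2/a^2)$. For $a=a(\delta)$ large this contradicts $b(s)\le1-\delta$. In the same way the mean is at least $-a$. Thus $\int(z^L)^2\dd\lambda_s\le a^2+e^2$, and we let $L\to\infty$.
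\end{proof}

The next lemma says that if $b$ is away from $0$ and $1$ at one scale, then it is close to $\frac12$ at much larger scales.

\begin{lem}\label{lem:trap}
For every $\delta\in(0,\frac14]$ there are $T,\kappa>0$, depending only on $\delta$, with the following property. If
\[
s_0+T\le s_1\le0,\qquad b(s_0)\in[\delta,1-\delta],\qquad\int_{s_0}^{s_1}\omega^2\dd s\le\kappa,
\]
then $|b(s_1)-\frac12|\le\delta$.
\end{lem}
\begin{proof}
Since $[\frac12-\delta,\frac12+\delta]\subseteq[\delta,1-\delta]$, the statement can be iterated. So we may assume $T\le s_1-s_0\le2T$. The function
\[
\alpha(s):=\big(2e^{2(s_1-s)}-1\big)^{-1/2}
\]
satisfies $\alpha'=\alpha+\alpha^3$, $\alpha(s_1)=1$ and $\alpha(s_0)\le e^{-T}$. Hence $(\partial_s+\mathcal L)\Phi(\alpha z)=0$. For $\varepsilon>0$ put
\[
w(s,z):=\Phi(\alpha(s)z)-\varepsilon\big(z^2+2(s_1-s)\big),
\]
so that $(\partial_s+\mathcal L)w=2\varepsilon z^2\ge0$.

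Take $\Theta$ smooth, convex and nondecreasing, with $\Theta=0$ on $(-\infty,0]$ and $r-\varepsilon\le\Theta(r)\le r^+$. Then $\zeta:=\Theta(w)$ is supported in $\{|z|\le\varepsilon^{-1/2}\}$ and satisfies $(\partial_s+\mathcal L)\zeta\ge0$. Moreover,
\[
\zeta(s_1,z)\le\Phi(z),\qquad\zeta(s_0,z)\ge\tfrac12-e^{-T}|z|-\varepsilon(z^2+4T+1).
\]
With $M=M(\delta)$, Lemma \ref{lem:OU} gives
\[
b(s_1)\ge\tfrac12-e^{-T}\sqrt M-\varepsilon(M+4T+1)-c(\varepsilon,T)\sqrt{2T\kappa}.
\]
Choose first $T$, then $\varepsilon$, then $\kappa$, so that each of the last three terms is at most $\delta/3$. The same argument with $-z$ in place of $z$ gives $1-b(s_1)\ge\frac12-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
By Corollary \ref{cor:Q}, $\capa_1(\{Q=\infty\})=0$. Let $Q(x)<\infty$, and suppose that $b(s)$ tends neither to $0$ nor to $1$ as $s\to-\infty$. By continuity, there are $\delta_0\in(0,\frac14]$ and arbitrarily negative $s_0$ with $b(s_0)\in[\delta_0,1-\delta_0]$. For every $\delta\le\delta_0$, Lemma \ref{lem:trap} gives $|b(s_1)-\frac12|\le\delta$ as soon as $\int_{-\infty}^{s_1}\omega^2\dd s\le\kappa(\delta)$. Hence $b(s)\to\frac12$.

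To prove \eqref{capest}, take $T,\kappa$ for $\delta=\frac14$. Suppose that $Q(x)\le\kappa$ and $b\not\to0$, so that $\lim b\ge\frac12$. If $b(-T)<\frac14$, then $b(s_0)=\frac14$ for some $s_0<-T$, and Lemma \ref{lem:trap} gives $b(0)\ge\frac14$. So the set in \eqref{capest} is covered by $\{Q>\kappa\}$ and two open sets of the form $\{\hh_r\chi_E>\frac15\}$ with $r\le2$. By \eqref{BEBV}, each of the latter has capacity at most $5e^2\|\chi_E\|_\BV$.
\end{proof}

\section{The theory for BV functions}

\subsection{Traces and the Leibniz rule}

\begin{proof}[Proof of item i) of Theorem \ref{main}]
By the coarea formula, there are countable dense sets $D_i\subseteq\RR\setminus\{0\}$ such that, for $r\in D_i$, either $\{F_i>r\}$ or its complement is in $\EE$. Let $\mathcal A$ be the countable algebra of subsets of $\RR^n$ generated by the half-spaces $\{y_i>r\}$ with $r\in D_i$. For every $B\in\mathcal A$, either $F^{-1}(B)$ or its complement is in $\EE$. By coarea again, there are $r_k\to\infty$ with $\|\chi_{\{|F|>r_k\}}\|_\BV\to0$.

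Put $\sigma_t:=F_*(\hh_t\delta_x)$. By Theorem \ref{thm:sets}, the following two properties hold for $x$ outside a $\capa_1$-null set, which we may enlarge to a Borel one:
\begin{itemize}
\item[-] for every $B\in\mathcal A$, $\sigma_t(B)$ converges to $0$, $\frac12$ or $1$;
\item[-] for some $k$, $\sigma_t(\{|y|>r_k\})\to0$ (this is where \eqref{capest} is used).
\end{itemize}
Given $\varepsilon>0$, cover $\{|y|\le r_k\}$ by finitely many disjoint boxes in $\mathcal A$ of diameter less than $\varepsilon$. Their limit masses lie in $\{0,\frac12,1\}$ and add up to $1$. Hence, in the bounded Lipschitz distance, $\sigma_t$ is eventually within $2\varepsilon$ of a fixed measure of the form $\frac12(\delta_y+\delta_{y'})$. These measures form a closed set, so $\sigma_t$ converges to one of them.

The limit is a Borel function of $x$, because $\sigma_t$ is continuous in $x$. Ordering its atoms lexicographically, we obtain Borel maps $F^l,F^r$.
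\end{proof}

Clearly the traces of $\varphi\circ F$, for $\varphi$ Lipschitz, are $\varphi(F^l)$ and $\varphi(F^r)$ up to their order. If $f\in\BV(\XX)$ is bounded, then $\hh_tf\to\bar f$ outside a $\capa_1$-null set. By Lemma \ref{lem:cap}, such sets can be ignored in all the identities below.

\begin{rem}
On $\RCD(K,N)$ spaces with $N<\infty$, the heat flow of a bounded BV function converges to its usual precise representative, a.e.\ for the codimension one Hausdorff measure (\cite{BGa}). Applying this to countably many functions $\varphi\circ F$, we see that our traces are those of \cite[Proposition 2.20]{BG}.\fr
\end{rem}

\begin{prop}[Leibniz rule]\label{prop:leib}
Formula \eqref{L} holds.
\end{prop}
\begin{proof}
Let $v\in\TestV(\XX)$. By \eqref{ibp}, applied to $g$ and the field $\hh_tf\,v$,
\[
\int\hh_tf\,v\cdot\dd\DD g+\int g\,v\cdot\nabla\hh_tf=-\int g\,\hh_tf\dive v .
\]
Since $g$ is bounded, \eqref{resh} shows that the second term differs by $o(1)$ from
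\[
\int g\dd\hh_t(v\cdot\DD f)=\int\hh_tg\,v\cdot\dd\DD f.
\]
Letting $t\searrow0$ and using dominated convergence, we get
\[
\int\bar f\,v\cdot\dd\DD g+\int\bar g\,v\cdot\dd\DD f=-\int fg\dive v .
\]
This identifies $\DD(fg)$.
\end{proof}

\begin{lem}\label{lem:jumps}
Let $f,g\in\BV(\XX)\cap\Lp^\infty(\mass)$. Let $(f^l,g^l)$ and $(f^r,g^r)$ be the traces of the pair $(f,g)$, and put $[f]:=f^r-f^l$, $[g]:=g^r-g^l$. Then
\[
[f]\,\DD g=[g]\,\DD f .
\]
\end{lem}
\begin{proof}
We compute $\DD(f^2g)$ in two ways with \eqref{L}:
\[
\overline{f^2}\,\DD g+2\bar f\bar g\,\DD f=\bar f\big(\bar f\,\DD g+\bar g\,\DD f\big)+\overline{fg}\,\DD f .
\]
Since $\overline{f^2}-\bar f^2=\frac14[f]^2$ and $\overline{fg}-\bar f\bar g=\frac14[f][g]$, this reads $[f]^2\DD g=[f][g]\DD f$. So the claim holds on $\{[f]\ne0\}$, and by symmetry on $\{[g]\ne0\}$. Elsewhere both sides vanish.
\end{proof}

\begin{cor}\label{cor:S}
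For $E\in\EE$ put $\partial^*E:=\{x:\hh_t\chi_E(x)\to\frac12\}$. Then $\per(E,\cdot)=\Sm\mres\partial^*E$.
\end{cor}
\begin{proof}
By \eqref{L}, $\DD\chi_E=2\bar\chi_E\DD\chi_E$. Hence $\per(E,\cdot)$ is concentrated on $\partial^*E$. Let $E'\in\EE$. On $\partial^*E$ we have $|[\chi_E]|=1$ and $|[\chi_{E'}]|\le1$, so Lemma \ref{lem:jumps} gives $\per(E',\cdot)\mres\partial^*E\le\per(E,\cdot)$. Thus $\Sm\mres\partial^*E\le\per(E,\cdot)$. The opposite inequality holds by the definition of $\Sm$.
\end{proof}

\subsection{The chain rule}

\begin{proof}[Proof of item ii) of Theorem \ref{main}]
At every point of $J_F$, some hyperplane $\{y_i=r\}$ with $r\in D_i$ strictly separates $F^l$ from $F^r$. Split $J_F$ into countably many Borel sets $J_j$, on each of which one such hyperplane works. Let $E_j\in\EE$ be $\{F_i>r\}$ or its complement.

On $J_j$ the limit of $F_*(\hh_t\delta_x)$ does not charge the hyperplane. Hence the traces of $(F,\chi_{E_j})$ are $(F^l,a^l)$ and $(F^r,a^r)$, with $\{a^l,a^r\}=\{0,1\}$. In particular $J_j\subseteq\partial^*E_j$, and $\Sm(J_j)<\infty$ by Corollary \ref{cor:S}.

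Define $\nu^J:=(a^r-a^l)\nu_{\chi_{E_j}}$ on $J_j$. If $\varphi$ is bounded, the formula on $J_j$ is Lemma \ref{lem:jumps} for the pair $(\varphi\circ F,\chi_{E_j})$, combined with Corollary \ref{cor:S}. The general case follows by truncating $\varphi$.
\end{proof}

For the diffuse part we need the following theorem of Alberti and Marchese.

\begin{thm}[{\cite[Theorem 1.1, Corollaries 6.5 and 8.3]{AM}}]\label{thm:AM}
Let $\sigma$ be a finite measure on $\RR^n$. There is a Borel field of linear subspaces $\mathcal W(y)\subseteq\RR^n$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item Every Lipschitz function $\varphi$ is differentiable along $\mathcal W(y)$ at $\sigma$-a.e.\ $y$. Moreover, $\varphi$ is the uniform limit of smooth equi-Lipschitz functions whose differentials along $\mathcal W(y)$ converge to that of $\varphi$ at $\sigma$-a.e.\ $y$.
\item Let $T$ be a finite $\RR^n$-valued measure whose divergence is a finite measure. Then the density of the absolutely continuous part of $T$ with respect to $\sigma$ belongs to $\mathcal W(y)$ for $\sigma$-a.e.\ $y$.
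\end{enumerate}
\end{thm}

\begin{proof}[Proof of \eqref{V} and of item iii) of Theorem \ref{main}]
Put $\mu:=|\DD F|$ and $\XX_0:=\XX\setminus J_F$.

\textsc{Step 1}. Let $\varphi_k\to\varphi$ pointwise, with $\varphi_k$ equi-Lipschitz and $\varphi_k(0)=0$. The densities of $\DD(\varphi_k\circ F)$ with respect to $\mu$ are equibounded, and $\varphi_k\circ F\to\varphi\circ F$ in $\Lp^1(\mass)$. Testing \eqref{ibp} with $v\in\mathcal V$, we see that these densities converge weakly in $\Lp^2_\mu(T\XX)$ to the density of $\DD(\varphi\circ F)$.

\textsc{Step 2}. Let $\varphi$ be $C^1$ and Lipschitz, with $\varphi(0)=0$. We claim that
\begin{equation}\label{C1}
\DD(\varphi\circ F)\mres\XX_0=\nabla\varphi(\bar F)\,\DD F\mres\XX_0 .
\end{equation}
Suppose first that $F$ takes values in a cube centred at $0$. On $\XX_0$ we have $\overline{\psi\circ F}=\psi(\bar F)$ for every polynomial $\psi$. Hence \eqref{L} and induction on the degree give \eqref{C1} for polynomials vanishing at $0$. These approximate $\varphi$ in $C^1$ on the cube, and \eqref{C1} follows.

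In general, apply this case to $F^k:=\Pi_k\circ F$, where $\Pi_k$ is the projection onto $[-k,k]^n$. On $\XX_0$ the map $F^k$ has no jumps and $\overline{F^k}=\Pi_k(\bar F)$. Moreover $\DD F^k\to\DD F$ in total variation. So the right hand side of \eqref{C1} passes to the limit. The left hand side does too, by Step 1 applied to $\varphi\circ\Pi_k$.

By item ii), $\DD F\mres J_F=(F^r-F^l)\otimes\nu^J\,\Sm\mres J_F$. Together with item ii) for $\varphi$ and with \eqref{C1}, this proves \eqref{V}.

\textsc{Step 3}. Let $\mathcal W$ be given by Theorem \ref{thm:AM} for $\sigma:=\bar F_*(\mu\mres\XX_0)$. Let $\Pi^\perp(y)$ be the orthogonal projection onto $\mathcal W(y)^\perp$. We claim that
\begin{equation}\label{perp}
\Pi^\perp(\bar F)\,\nu_F=0\qquad\mu\text{-a.e.\ on }\XX_0 .
\end{equation}
For $v\in\mathcal V$ put $\nu_F\cdot v:=(\nu_{F,i}\cdot v)_i\in\RR^n$. Define a finite $\RR^n$-valued measure $T$ on $\RR^n$ by
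\[
\langle T,\theta\rangle:=\int\Big(\int_0^1\theta\big(rF^r+(1-r)F^l\big)\dd r\Big)\cdot(\nu_F\cdot v)\dd\mu,\qquad\theta\in C_b(\RR^n;\RR^n).
\]
By \eqref{V}, \eqref{ibp} and $\int\dive v=0$, we have $\langle T,\nabla\psi\rangle=-\int\psi(F)\dive v$ for $\psi\in C_c^\infty(\RR^n)$. So $T$ has the finite measure $F_*(\dive v\,\mass)$ as its divergence.

Write $T=T'+T''$, according to the splitting of $\XX$ into $\XX_0$ and $J_F$. Then $T'\ll\sigma$, and $T''$ has mass at most $\int_{J_F}|v|\dd\mu$. By Theorem \ref{thm:AM} b), $-\Pi^\perp T'$ is the absolutely continuous part of $\Pi^\perp T''$. Hence
\[
\Big|\int_{\XX_0}\Pi^\perp(\bar F)(\nu_F\cdot v)\dd\mu\Big|\le\int_{J_F}|v|\dd\mu .
\]
By density this holds for all $v\in\Lp^2_\mu(T\XX)$. Choose $v=\chi_{\XX_0}(\Pi^\perp(\bar F)\nu_F)_i$. The right hand side is then $0$, and the $i$-th component of the integral on the left is $\int|v|^2\dd\mu$. This proves \eqref{perp}.

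\textsc{Step 4}. By \eqref{perp}, $V(x)\subseteq\mathcal W(\bar F(x))$ for $\mu$-a.e.\ $x\in\XX_0$. The differentiability statement therefore follows from Theorem \ref{thm:AM} a). Take the smooth approximations $\varphi_k$ given there, normalized by $\varphi_k(0)=0$. Then $\nabla\varphi_k(\bar F)\nu_F\to\nabla_V\varphi(\bar F)\nu_F$ boundedly and $\mu$-a.e.\ on $\XX_0$. We conclude by \eqref{C1} and Step 1.
\end{proof}

\subsection{The rank-one property}
Fix $\varepsilon,M>0$. The function $\eta_M(r):=r-M\log(1+r/M)$ satisfies, for $r\geq0$,
\[
0\le\eta_M'\le1,\qquad0\le r\eta_M''(r)\le1,\qquad\tfrac r2-M\le\eta_M(r)\le r,\qquad\lim_{M\to\infty}\eta_M(r)=0 .
\]
For $2\times2$ matrices $G$ near the cone of positive semidefinite ones, put
\[
W:=(\varepsilon^2+\tr G)^{1/2},\qquad U:=\frac{\det G}{W^3},\qquad\Psi(G):=c\,(W-\varepsilon)-\eta_M(U).
\]
We write $\Psi_{ij}:=\partial\Psi/\partial G_{ij}$. For a pair $A=(a_1,a_2)$ of vectors in a Hilbert space, let $G(A):=(a_i\cdot a_j)_{ij}$.

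\begin{lem}\label{lem:alg}
There is an absolute constant $c$ such that the following holds for all $\varepsilon,M>0$, every separable Hilbert space $\mathcal H$ and every $A\in\mathcal H^2$.
\begin{enumerate}[label=\roman*)]
\item At $G(A)$ we have $\Psi_{12}=\Psi_{21}$ and $|\Psi_{12}|\le\Psi_{ii}\le C/W$ for $i=1,2$.
\item Let $H_1,H_2$ be symmetric Hilbert--Schmidt operators on $\mathcal H$, let $\{e_k\}_k$ be an orthonormal basis, and put $B_k:=(H_1e_k,H_2e_k)$. Then
\[
\sum_k\frac{\mathrm d^2}{\mathrm dr^2}\Big|_{r=0}\Psi\big(G(A+rB_k)\big)\ge0 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Item i) holds for $c$ large, because $\partial W/\partial G_{ij}=\delta_{ij}/(2W)$ and $|\partial U/\partial G_{ij}|\le C/W$.

For item ii), view $W=|\hat A|$ and $U=|a_1\wedge a_2|^2/|\hat A|^3$ as functions of $\hat A:=(A,\varepsilon)\in\mathcal H^2\times\RR$. They are smooth and positively $1$-homogeneous away from the origin, with bounds independent of $\mathcal H$. Decompose
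\[
(B_k,0)=\gamma_k\frac{\hat A}W+N_k,\qquad N_k\perp\hat A,
\]
and let $\partial_k$ be the derivative in the direction $(B_k,0)$. Put $\theta:=U/W=|a_1\wedge a_2|^2/W^4$. By homogeneity, the Hessians of $W$ and $U$ vanish on $\hat A$. Hence
\begin{equation}\label{dersU}
\partial_k^2W=\frac{|N_k|^2}W,\qquad|\partial_k^2U|\le C\frac{|N_k|^2}W,\qquad|\partial_kU|\le\theta|\gamma_k|+2\sqrt\theta\,|N_k| .
\end{equation}
In the last bound we used that, in the direction $N_k$, the derivative of $W$ is zero and that of $a_1\wedge a_2$ has norm at most $W|N_k|$.

We now use the symmetry of $H_1,H_2$ to control the radial components $\gamma_k$. Put $\gamma:=\sum_k\gamma_ke_k$. Then $H_i=W^{-1}a_i\otimes\gamma+H_i'$, where $|H_1'|^2+|H_2'|^2\le\sum_k|N_k|^2$. Taking antisymmetric parts gives $|a_i\wedge\gamma|^2\le2W^2|H_i'|^2$. On the other hand, if $g_{\min}\le g_{\max}$ are the eigenvalues of $G(A)$, then
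\[
\sum_i|a_i\wedge\gamma|^2\ge(\tr G-g_{\max})|\gamma|^2=g_{\min}|\gamma|^2\ge\frac{\det G}{W^2}|\gamma|^2=W^2\theta|\gamma|^2 .
\]
We obtain the refined Kato inequality
\begin{equation}\label{kato}
\theta\sum_k\gamma_k^2\le2\sum_k|N_k|^2 .
\end{equation}
If $U>0$, then \eqref{dersU}, \eqref{kato} and $\eta_M''(U)\le1/(\theta W)$ give
\[
\sum_k\eta_M''(U)(\partial_kU)^2\le\frac1W\sum_k\big(2\theta\gamma_k^2+8|N_k|^2\big)\le\frac{12}W\sum_k|N_k|^2 .
\]
If $U=0$, then $\partial_kU=0$ and the same bound is trivial. Therefore $\sum_k\partial_k^2\Psi\ge(c-C-12)W^{-1}\sum_k|N_k|^2$, which is nonnegative for $c$ large.
\end{proof}

\begin{proof}[Proof of item iv) of Theorem \ref{main}]
It suffices to prove that
\begin{equation}\label{goal}
u(\nu_F)|\DD F|\ll\mass\qquad\text{for every }F\in\BV(\XX)^2 .
\end{equation}
Indeed, for general $n$ we apply \eqref{goal} to each pair $(F_i,F_j)$. By homogeneity, $\nu_{F,i}\wedge\nu_{F,j}=0$ a.e.\ for the singular part of $|\DD F|$, so there the matrix $(\nu_{F,i}\cdot\nu_{F,j})$ has rank one.

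As $u$ is Lipschitz and homogeneous, \eqref{goal} is stable under convergence of $\DD F$ in total variation. So we may assume that $F$ is bounded. Put $\mu:=|\DD F|$, $f_i:=\hh_tF_i$, $A_t:=(\nabla f_1,\nabla f_2)$ and $G:=G(A_t)$.

\textsc{Step 1}. We claim that, for $t\in(0,1]$,
\begin{equation}\label{mono}
\frac{\mathrm d}{\mathrm dt}\int\Psi(G)\le C\mu(\XX).
\end{equation}
The curve $t\mapsto G$ is $C^1$ in $\Lp^1(\mass)$ and locally bounded in $\Lp^\infty(\mass)$, and $\Psi(0)=0$. Hence the left hand side equals $2\sum_{ij}\int\Psi_{ij}\nabla f_i\cdot\nabla\Delta f_j$. The coefficients $\Psi_{ij}=\Psi_{ij}(G)$ are bounded and belong to $\HS(\XX)+\RR$.

Apply \eqref{boch} to the functions $f_1$, $f_2$, $f_1+f_2$, $f_1-f_2$, with the respective weights
\[
\Psi_{11}-|\Psi_{12}|,\qquad\Psi_{22}-|\Psi_{12}|,\qquad\Psi_{12}^+,\qquad\Psi_{12}^- .
\]
These are nonnegative by Lemma \ref{lem:alg} i). Summing the four inequalities, we get
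\[
\frac{\mathrm d}{\mathrm dt}\int\Psi(G)\le-\int\sum_{ij}\big(\nabla\Psi_{ij}\cdot\nabla G_{ij}+2\Psi_{ij}\Hess f_i:\Hess f_j\big)+2\int\sum_{ij}\Psi_{ij}G_{ij}.
\]
Write the first integrand in a local orthonormal basis of the separable Hilbert module $\Lp^2(T\XX)$, and use $\nabla G_{ij}=\Hess f_i\nabla f_j+\Hess f_j\nabla f_i$. It is then exactly the sum in Lemma \ref{lem:alg} ii) with $A=A_t$ and $H_i=\Hess f_i$, so it is nonnegative. The second integrand is at most $C|A_t|^2/W\le C|A_t|$. Now \eqref{mono} follows from \eqref{BEBV}.

\textsc{Step 2}. Integrate \eqref{mono} between $t$ and $s$, where $0<t<s\le1$, and let $\varepsilon\searrow0$. Since $0\le W-\varepsilon\le|A_t|$ and $0\le U\le|A_t|$, dominated convergence gives
\begin{equation}\label{equi}
\int\eta_M(u(A_t))\le\int\eta_M(u(A_s))+c\Big(\int|A_t|-\int|A_s|\Big)+Cs\,\mu(\XX).
\end{equation}
Put $\sigma:=u(\nu_F)\mu$. Let $Z$ be compact with $\mass(Z)=0$, and let $O\supseteq Z$ be open and bounded. By \eqref{resh} and the weak convergence $\hh_t\sigma\rightharpoonup\sigma$, we have $\liminf_{t\searrow0}\int_Ou(A_t)\dd\mass\ge\sigma(Z)$. Since $\eta_M\geq0$ and $\eta_M(r)\ge\frac r2-M$,
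\[
\liminf_{t\searrow0}\int\eta_M(u(A_t))\ge\tfrac12\sigma(Z)-M\mass(O).
\]
We can make $\mass(O)$ arbitrarily small. Thus \eqref{equi} and \eqref{BEBV} yield
\[
\tfrac12\sigma(Z)\le\int\eta_M(u(A_s))+c\Big(\mu(\XX)-\int|A_s|\Big)+Cs\,\mu(\XX).
\]
As $M\to\infty$, the first term tends to $0$ by dominated convergence. As $s\searrow0$, the other two tend to $0$ by \eqref{BEBV}. Hence $\sigma(Z)=0$, and \eqref{goal} follows by inner regularity.
\end{proof}

\subsection{An example}
The differential of a BV function is defined in \cite{BG} on every metric measure space, so one may ask whether the curvature bound can be dropped as well. It cannot, even on doubling spaces with a Poincar\'e inequality; see \cite{Lah} for the sharp Leibniz inequality in that setting.

\begin{ex}\label{ex}
Let $\XX$ consist of three unit segments glued at a common endpoint $o$, with the length distance and the length measure. Let $\chi_1,\chi_2,\chi_3$ be the characteristic functions of the segments, so that $|\DD\chi_i|=\delta_o$. Suppose that \eqref{L} holds for some choice of representatives.

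From $\chi_i^2=\chi_i$ we get $\bar\chi_i(o)=\frac12$. From $\chi_i\chi_j=0$ we then get $\DD\chi_i=-\DD\chi_j$ for $i\ne j$. Hence $\DD\chi_1=-\DD\chi_2=\DD\chi_3=-\DD\chi_1$, which contradicts $|\DD\chi_1|=\delta_o$.\fr
\end{ex}

\end{document}
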